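\documentclass[a4paper]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\usepackage{fullpage}

\newcommand{\BF}{\mathbb F}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BC}{\mathbb C}
\newcommand{\CO}{\mathcal O}
\newcommand{\CJ}{\mathcal J}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fE}{\mathfrak E}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GSp}{\mathrm{GSp}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
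\newtheorem{fact}[thm]{Fact}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Trace zero primes for almost all odd genus two curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A prime $\fp$ is called a trace zero prime of a curve over a number field $K$ if
the curve has exactly $N\fp+1$ points modulo $\fp$. Elkies proved that an elliptic
curve over $\BQ$ has infinitely many. The Lang--Trotter conjecture predicts the
same for generic curves of genus two. We prove this prediction, over every $K$,
for a density one set of the curves $y^2+xy=g(x)$ with $g$ a monic integral
quintic. More generally, we prove it for almost all curves $y^2=f(x)$, with $f$ a
monic integral quintic, whose Jacobian is not potentially supersingular at any
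dyadic prime of local degree at most $3$. The proof applies Hilbert reciprocity to
the equations of Humbert surfaces of discriminant $5$ modulo $8$. The terms at
the bad primes are removed by comparing two curves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $C$ be a smooth projective curve over a number field $K$. A prime $\fp$ of
good reduction is called a \emph{trace zero prime} of $C$ if
$$
\#C(\BF_\fp)=N\fp+1 .
$$
For an elliptic curve over $\BQ$ these are, apart from $2$ and $3$, the
supersingular primes. Elkies \cite{El1} proved that there are infinitely many.

For a curve of genus two over $\BQ$ whose Jacobian has geometric endomorphism ring
$\BZ$, Cojocaru, Davis, Silverberg and Stange \cite{CDSS} extended the conjecture
of Lang and Trotter \cite{LT}. They predict that the number of trace zero primes up
to $X$ is asymptotic to a constant times $\sqrt X/\log X$. Upper bounds are known
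\cite{CDSS} \cite{CW}, but we know of no published result giving infinitely many
such primes. Elkies' argument has been carried to number fields with a real place
\cite{El2} and to other modular and Shimura curves \cite{Jao} \cite{LMPT}
\cite{Chen}; in these works the moduli space has dimension one. Following Charles
\cite{Cha}, Shankar, Shankar, Tang and Tayou \cite{SSTT} \cite{Tay} showed that an
abelian surface has infinitely many geometrically non-simple reductions. Every
trace zero prime gives such a reduction, but not conversely.

In this paper we treat curves of genus two with a rational Weierstrass point. They
are Zariski dense in the three-dimensional moduli space. Our result is simplest
for the following family.

\begin{thmA}
Let $K$ be any number field. For a density one set of monic quintics
$g\in\CO_K[x]$, the curve $y^2+xy=g(x)$ has genus two, its Jacobian has geometric
endomorphism ring $\BZ$, and it has infinitely many trace zero primes.
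\end{thmA}

The term $xy$ is there only to prevent supersingular reduction at $2$. The general
statement is the following.

\begin{thmB}
Let $K$ be any number field. Let $\fX$ be the set of separable monic quintics
$f\in\CO_K[x]$ such that the Jacobian of $C_f:y^2=f(x)$ is not potentially
supersingular at any prime $v\mid2$ with $[K_v:\BQ_2]\le3$. Then the set of
$f\in\fX$ for which $C_f$ has only finitely many trace zero primes has density
zero.
\end{thmB}

For fields such as $\BQ(\zeta_5)$, $\BQ(\zeta_8)$ and $\BQ(\sqrt[4]2)$ the
condition at $2$ is empty.

\begin{thmC}
Suppose that $[K_v:\BQ_2]\ge4$ for all $v\mid2$. Then $C_f$ has infinitely many
trace zero primes for a density one set of monic quintics $f\in\CO_K[x]$.
\end{thmC}

For $D\equiv5\bmod8$, let $\Psi_D(f)$ be the equation of the Humbert surface of
discriminant $D$, and let $\Delta(f)$ be the discriminant of $f$. We apply Hilbert
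reciprocity to $(\Psi_D(f),\Delta(f))$, as Elkies applies quadratic reciprocity to
values of class polynomials. A good prime contributes only if it has trace zero,
and its contribution counts vectors of norm $D$ in a chain of binary lattices
(Proposition \ref{good}). We do not compute the contribution of a bad prime. We
show that it is locally constant in $f$, uniformly for suitable $D$ (Proposition
\ref{bad}), so it cancels between two nearby curves. A regular chain cannot be
cancelled by finitely many chains at other primes (Proposition \ref{parity}).
Hence one of the two curves has infinitely many trace zero primes (Theorem
\ref{compare}). Regular chains are frequent enough (Proposition \ref{count}) that
every subset of $\fX$ of positive upper density contains a suitable pair.

These theorems give no growth rate, and they do not cover every individual curve.
Remark \ref{limits} explains the roles of the Weierstrass point and of the
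condition at $2$.

\medskip\noindent\textbf{Notations.}
Fix a $\BZ$-basis of $\CO_K$ and identify monic quintics with
$\CO_K^5=\BZ^{5[K:\BQ]}$. Densities are taken with respect to cubes centred at the
origin. The Jacobian of $C_f$ is $J_f$, and $f$ is \emph{generic} if it is
separable and $\End(J_{f,\ov K})=\BZ$. The Galois group of $f$ is viewed as a
subgroup of $S_5$, and $G_k$ is the absolute Galois group of a field $k$.
Potentially supersingular means potentially good with supersingular reduction.
The letter $D$ denotes a positive integer $\equiv5\bmod8$; it is never a square.
A sum $\sum_{\pm x}$ runs over pairs $\{x,-x\}$. The standard results that we use
are stated in the appendix.

\section{Humbert polynomials and Hilbert symbols}

We begin with the lattice of special endomorphisms; see \cite{Kani} \cite{KR}. Let
$A$ be a principally polarized abelian surface over a field $k$, with Rosati
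involution $\dagger$. Put
$$
L(A):=\{\theta\in\End(A_{\ov k})\mid\theta^\dagger=\theta\}/\BZ .
$$
A symmetric $\theta$ has characteristic polynomial $(T^2-aT+b)^2$ with
$a,b\in\BZ$. For its class $x$, put $\wt x:=2\theta-a$ and
$Q(x):=\wt x^{\,2}=a^2-4b$. Then $Q$ is positive definite, and $Q\bmod2$ is
additive. If $Q(x)=D$, then $x$ has a unique representative $\theta_x$ satisfying
\begin{equation}\label{theta}
\theta^\dagger=\theta,\qquad \theta^2-\theta=(D-1)/4 .
\end{equation}
We have $\theta_{-x}=1-\theta_x$, and every solution of \eqref{theta} is some
$\theta_x$.

Let $V$ be the space of self-adjoint endomorphisms of trace zero of a
four-dimensional symplectic space over $\BQ_\ell$. It is a quadratic space of
dimension $5$. The group $\GSp_4(\BQ_\ell)$ acts on it by conjugation through
$\mathrm{SO}(V)$, and only the scalars act trivially. For the Tate module of $A$,
the map $x\mapsto\wt x$ embeds $L(A)\otimes\BQ_\ell$ isometrically in $V$.

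\begin{lem}\label{rank}
Suppose that $\sigma\in\GSp_4(\BQ_\ell)$ acts as $-1$ on a non-degenerate subspace
$P\subset V$ of dimension $3$. Then $\sigma^2$ is a scalar. If
$\varphi\in\GSp_4(\BQ_\ell)$ commutes with $\sigma$ and fixes $P$ pointwise, then
$\varphi^2$ is a scalar.
\end{lem}

\begin{proof}
On the plane $P^\perp$ the isometry $\sigma$ has determinant $-1$. So it is a
reflection, and its two eigenlines are anisotropic. The isometry $\varphi$
preserves these lines, so it acts on each by a sign. Thus $\sigma^2$ and
$\varphi^2$ act trivially on $V$.
\end{proof}

\subsection{Action on the $2$-torsion}

After ordering the roots of $f$, the group $J_f[2]$ is the space $M$ of even
subsets of $\{1,\dots,5\}$. The Weil pairing is $e(u,w)=\#(u\cap w)\bmod2$. Since
$(D-1)/4$ is odd, a solution of \eqref{theta} acts on $M$ by an element of
$$
\Omega:=\{\omega\in\End(M)\mid\omega\text{ self-adjoint},\ \omega^2+\omega+1=0\}.
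$$
We call this element its \emph{label}. If $\theta_x$ has label $\omega$, then
$\theta_{-x}$ has label $\omega+1$. So the Galois group of $f$ detects the sign of
$x$; compare \cite{Wil} for $D=5$.

\begin{lem}\label{labels}
Let $\omega\in\Omega$ and $\sigma\in S_5$.

{\rm(i)} If $\sigma\omega\sigma^{-1}=\omega$, then $\sigma$ is even. If
$\sigma\omega\sigma^{-1}=\omega+1$, then $\sigma$ is a $4$-cycle.

{\rm(ii)} The group $S_5$ is transitive on $\Omega$, and the stabilizer $H$ of
$\{\omega,\omega+1\}$ has order $20$.
\end{lem}

\begin{proof}
Through $\omega$ the space $M$ is a plane over $\BF_4$, and $e=\Tr\langle\ ,\
\rangle$ for a unique $\BF_4$-bilinear form. This form is alternating, because
$e(c^2u,u)=e(cu,cu)=0$ for $c\in\BF_4$. Hence $\mathrm{Sp}_4(\BF_2)$ is transitive
on $\Omega$ with stabilizer $\SL_2(\BF_4)$, and $\#\Omega=720/60=12$.

(i) Every odd permutation has a power which is a transposition or a $4$-cycle.
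Neither lies in $\SL_2(\BF_4)$: this group has no element of order $4$, and for a
transposition $\tau$ the map $\tau-1$ has rank one over $\BF_2$.

Suppose that $\sigma$ is semilinear. If it is an involution, then
$\langle\sigma u,u\rangle$ equals its own conjugate, so $e(\sigma u,u)=0$ for all
$u$. But an involution in $S_5$ moves some $i$ and fixes some $j$, and $u=\{i,j\}$
gives $e(\sigma u,u)=1$. So no odd power of $\sigma$ is an involution. Its order
is therefore divisible by $4$.

(ii) An element of order $3$ in $\SL_2(\BF_4)$ fixes no non-zero vector, whereas a
$3$-cycle does. So the stabilizer of $\omega$ in $S_5$ is a subgroup of $A_5$ of
order prime to $3$. Its order is at most $10$, and the orbit of $\omega$ is all of
$\Omega$.
\end{proof}

\subsection{The polynomials $\Psi_D$}

Let $\beta_1,\dots,\beta_5$ be variables, $\delta=\prod_{i<j}(\beta_i-\beta_j)$,
and $Y=\Spec\BZ[\beta_1,\dots,\beta_5,1/2\delta]$. The Jacobian of
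$y^2=\prod(x-\beta_i)$ is an abelian scheme over $Y$. Fix $\omega\in\Omega$, and let
$Z_D\to Y$ be the scheme of solutions of \eqref{theta} with label $\omega$.

By Fact \ref{F:special}, \'etale locally on $Y$ the scheme $Z_D$ is a finite
disjoint union of effective Cartier divisors. Their sum is a Cartier divisor on
$Y$. It is $H$-invariant, since $\theta\mapsto1-\theta$ exchanges the labels
$\omega$ and $\omega+1$. It is the divisor of a polynomial
$F_D\in\BZ[1/2][\beta_1,\dots,\beta_5]$ prime to $\delta$, which is unique up to a
constant. So $H$ acts on $F_D$ by a character with values $\pm1$. As $H$ is the
Frobenius group of order $20$, this character is trivial or the sign. In the
second case we replace $F_D$ by $\delta F_D$. Now $F_D$ is $H$-invariant, and
$$
\Psi_D:=\prod_{\sigma\in S_5/H}\sigma F_D
$$
is a polynomial over $\BZ[1/2]$ in the coefficients of $f$. By Lemma
\ref{labels}(ii), in the completed local ring of a geometric point of $Y$ with
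fibre $A$ we have
\begin{equation}\label{local equation}
\Psi_D=(\text{unit})\cdot\prod_{\pm x\in L(A),\ Q(x)=D}g_x ,
\end{equation}
where $g_x=0$ is the locus over which $\theta_x$ lifts. In particular
$\Psi_D(f)\ne0$ for generic $f$.

For a place $v$ of $K$ and a monic quintic $f\in K_v[x]$ with
$\Psi_D(f)\Delta(f)\ne0$, define $s_v(f,D)\in\BF_2$ by the Hilbert symbol
$$
(-1)^{s_v(f,D)}=(\Psi_D(f),\Delta(f))_v .
$$
For generic $f\in\CO_K[x]$, Hilbert reciprocity gives
\begin{equation}\label{reciprocity}
\sum_v s_v(f,D)=0\qquad\text{for every }D .
\end{equation}

\begin{lem}\label{no cycle}
If the Galois group $G$ of $f$ over $K_v$ contains no $4$-cycle, then
$s_v(f,D)=0$. This holds when $v$ is archimedean, and when $f$ is integral with
exactly four distinct roots modulo $v$.
\end{lem}

\begin{proof}
Group the factors of $\Psi_D(f)$ into $G$-orbits. This writes $\Psi_D(f)$ as a
product of norms from the fixed fields of groups $G\cap\sigma H\sigma^{-1}$. By
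Lemma \ref{labels}(i) these groups consist of even permutations. So the fields
contain $\sqrt{\Delta(f)}$, and the symbol is trivial. For archimedean $v$ we have
$\#G\le2$. In the last case $G$ preserves the pair of congruent roots, and a
$4$-cycle preserves no pair.
\end{proof}

\subsection{Good primes}

A \emph{$p$-chain} is a positive definite integral quadratic lattice $(\Lambda,Q)$
of rank at most $2$, together with subgroups
$\Lambda=\Lambda^1\supset\Lambda^2\supset\cdots$ of $p$-power index. Put
$$
\mu(x):=\sup\{n\mid x\in\Lambda^n\},\qquad
m_\Lambda(D):=\sum_{\pm x\in\Lambda,\ Q(x)=D}\mu(x).
$$
The chain is \emph{separated} if $\mu(x)<\infty$ for all $x\ne0$.

Let $v$ lie over an odd prime $p$. Call $v$ a \emph{quartic prime} of
$f\in\CO_v[x]$ if $f\bmod v$ has an irreducible factor of degree $4$. Then $J_f$ has
good reduction $\ov J$, and the Frobenius $\varphi$ permutes the roots as a
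$4$-cycle. Let $\breve\CO_v$ be the completed strict henselization of $\CO_v$. For
$x\in L(\ov J)$, let $\mu(x)$ be the supremum of the $n$ such that a representative
of $x$ lifts to $J_f\otimes\breve\CO_v/v^n$. Define
$$
\Lambda_v(f):=\{x\in L(\ov J)\mid\varphi x=-x\}.
$$
Since $\varphi^2$ is non-trivial on $\ov J[2]$, Lemma \ref{rank} with $\ell=2$
gives $\rank\Lambda_v(f)\le2$. By Fact \ref{F:special}(iv), the function $\mu$ makes
$\Lambda_v(f)$ a $p$-chain.

\begin{prop}\label{good}
Let $f\in\CO_K[x]$ be generic and $v\nmid2\Delta(f)$. If $v$ is not a quartic prime,
then $s_v(f,D)=0$. If $v$ is a quartic prime, then $\Lambda_v(f)$ is separated and
$$
s_v(f,D)\equiv m_{\Lambda_v(f)}(D)\bmod 2 .
$$
If moreover $\Lambda_v(f)\ne0$, then $v$ is a trace zero prime of $C_f$.
\end{prop}

\begin{proof}
The first assertion is Lemma \ref{no cycle}. Let $v$ be quartic. An endomorphism
that lifts to all orders algebraizes to an endomorphism of $J_f$ over
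$\breve\CO_v$, so it is an integer. Hence $\mu(x)<\infty$ for $x\ne0$.

As $\Delta(f)$ is a non-square unit, \eqref{local equation} gives
$$
s_v(f,D)\equiv\ord_v\Psi_D(f)=\sum_{\pm x\in L(\ov J),\ Q(x)=D}\mu(x).
$$
The function $\mu$ is $\varphi$-invariant, so orbits of pairs of even length may be
dropped. Let $\{\pm x\}$ have an orbit of odd length $n$. Then $\varphi^n$ is a
$4$-cycle, and $\varphi^nx=-x$ by Lemma \ref{labels}(i). The sublattice $L'$ on
which $\varphi^n=-1$ has rank at most $2$ by Lemma \ref{rank}. On $L'$ the isometry
$\varphi^2$ has odd order. It fixes $\sum_{j=0}^{n-1}\varphi^{2j}x$, which has odd
norm and so is non-zero. Therefore $\varphi^2=1$ on $L'$, and $\varphi x=-x$. This
proves the formula.

Finally, if $0\ne x\in\Lambda_v(f)$, then $\wt x$ is invertible on the rational Tate
module and anticommutes with Frobenius. So Frobenius has trace zero.
\end{proof}

\subsection{Bad primes}

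Let $v$ be any finite place. Call an open ball $U\subset\CO_v^5$ of separable
quintics \emph{admissible} if there are finitely many positive definite integral
forms of rank at most $2$ with the following property: for every $D$ represented by
none of them, $s_v(f,D)$ is constant on $\{f\in U\mid\Psi_D(f)\ne0\}$. The ball
does not depend on $D$.

\begin{prop}\label{bad}
Let $f_0\in\CO_v^5$ be separable.

{\rm(i)} If $v\nmid2$, or if $J_{f_0}$ is not potentially supersingular, then $f_0$
lies in an admissible ball.

{\rm(ii)} The potentially supersingular locus is open.

{\rm(iii)} If $v\mid2$ and $[K_v:\BQ_2]\ge4$, then almost every point of $\CO_v^5$,
for Haar measure, lies in an admissible ball.
\end{prop}

\begin{proof}
Write $k=K_v$, with uniformizer $\varpi$ and residue characteristic $p$. Put
$d=\Delta(f_0)$, $R=\CO_k[[t_0,\dots,t_4]]$ and
$f_t=f_0+\varpi^n\sum t_ix^i$. We take $n$ so large that $\Delta(f_t)/d$ is the
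square of a unit of $R$.

\emph{Step 1: a model over the disc.}
Choose a finite Galois extension $k'/k$ over which $C_{f_0}$ has a stable model.
After enlarging $k'$, this model comes from an $\CO_{k'}$-point of an affine
\'etale chart $\Spec B$ of the stack $\ov{\mathcal M}_2$ \cite{DM}. By the implicit
function theorem, the classifying map of $C_f$ lifts analytically to the chart near
$f_0$. The finitely many generators of $B$ become convergent power series with
integral values at $f_0$. For large $n$ they lie in
$R':=\CO_{k'}[[t_0,\dots,t_4]]$. So $C_{f_t}$ extends to a stable curve over $R'$.

This extension is unique because $R'$ is normal, so it carries a semilinear action
of $\Gal(k'/k)$. Let $\CJ$ be its Jacobian, a semi-abelian scheme over $R'$, and
let $\ov J$ be the geometric closed fibre. All points of the disc have the same
$\ov J$, which proves (ii). The group $G_k$ acts on $\End(\ov J)$ through a finite
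quotient.

\emph{Step 2: reduction to prime factors.}
The ring $R[1/p]$ is factorial. Call a prime factor $\fh$ of $\Psi_D(f_t)$ in this
ring \emph{inert} if its residue field $\kappa$ does not contain $\sqrt d$. Suppose
that there is no inert factor. If $d$ is a square in $k$, then $s_v=0$ on the
disc. Otherwise every factor splits in the factorial ring
$R[1/p]\otimes_kk(\sqrt d)$. Therefore
$$
\Psi_D(f_t)=\varpi^c\,u(t)\,\mathrm N_{k(\sqrt d)/k}(G(t))
$$
with $u\in R^\times$ and $G\in R[1/p]\otimes_kk(\sqrt d)$. For
$t\in(4\varpi\CO_k)^5$ the quotient $u(t)/u(0)$ is a square. So $s_v(f_t,D)$ is
constant on this ball, which does not depend on $D$.

\emph{Step 3: specialization of an inert factor.}
Let $\fh$ be inert. As $R[1/p]$ is flat over $k[t_0,\dots,t_4]$, the prime $\fh$
lies over a point of codimension at most one in the space of quintics. By Fact
\ref{F:special}(ii), the lattice of the Jacobian over $\kappa$ has rank one. So it
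contains exactly one pair $\pm x$ of norm $D$. Since $\sqrt d\notin\kappa$, some
$\sigma\in G_\kappa$ permutes the roots oddly. By Lemma \ref{labels}(i), we have
$\sigma x=-x$ and $\sigma$ is a $4$-cycle.

Let $\ov R$ be the integral closure of $R/(\fh\cap R)$ in $\ov\kappa$. It is a
local ring containing $\CO_{\ov k}$. By Fact \ref{F:semi}(i), $\theta_x$ extends to
$\CJ\otimes_{R'}\ov R$, and so it specializes to $\ov\theta\in\End(\ov J)$.
Specialization is equivariant for $G_\kappa\to G_k$. Thus
$$
\ov\theta^2-\ov\theta=(D-1)/4,\qquad\sigma\ov\theta=1-\ov\theta .
$$
We may also specialize $\theta_x$ first to a $\ov k$-point of $\fh$ in the disc.
This shows that $\ov\theta$ is the reduction of a symmetric endomorphism of the
fibre at such a point.

\emph{Step 4: proof of} (i).
We show that $D$ is then represented by one of finitely many definite forms of rank
at most $2$, which do not depend on $D$ or $\fh$.

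If $\ov J$ has toric rank $1$, then $\ov\theta$ acts on the torus by an integer.
This is impossible, since $D$ is not a square.

Suppose that $\ov J$ has toric rank $2$. Each node of the stable curve has a local
equation $zw=h$, where $h$ is invertible away from $p=0$. So $h$ is a unit times a
power of the uniformizer of $k'$. By Fact \ref{F:semi}(ii), all $\ov k$-points of the
disc give the same monodromy pairing on the character group $\BZ^2$. Then
$2\ov\theta-1$ is a self-adjoint endomorphism of $\BZ^2$ of trace zero and with
square $D$. Self-adjoint endomorphisms of trace zero form a lattice of rank $2$, on
which the square is a positive definite form.

Suppose that $\ov J$ is an abelian surface. Then $D$ is represented by
$$
L_\sigma:=\{x\in L(\ov J)\mid\sigma x=-x\},
$$
and there are finitely many such lattices. If $p$ is odd, then $\sigma$ has order
$4$ on $\ov J[2]$, and $\rank L_\sigma\le2$ by Lemma \ref{rank}. If $p=2$, consider
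the action of $G_k$ on $T_3(\ov J)$. The subgroup $G_{k'}$ acts through its
unramified quotient, so its image is central. Choose a positive power
$\varphi\in G_{k'}$ of Frobenius that fixes $L(\ov J)$. If $\rank L_\sigma\ge3$,
then $\varphi^2$ is a scalar by Lemma \ref{rank}, and $\ov J$ is supersingular.
This proves (i).

\emph{Step 5: proof of} (iii).
We may assume that $\ov J$ is supersingular, and that its endomorphisms are defined
over the residue field of $k'$. We use $p$-adic periods as in Maulik and Poonen
\cite{MP}. Let $\nu_1,\nu_2$ be a basis of the Hodge subbundle of
$H^1_{\mathrm{dR}}(\CJ)$. By Fact \ref{F:cris}, each $x\in L(\ov J)\otimes\BQ_2$
defines an analytic function on the open disc,
$$
h_x(t):=\langle\wt x\,\nu_1(t),\nu_2(t)\rangle ,
$$
where the bracket is the polarization form. It is linear in $x$, and it vanishes at
every point to whose fibre $x$ lifts. By versality the Hodge planes are Zariski
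dense among the Lagrangian planes. Only scalars preserve all Lagrangian planes, so
$h_x$ is not identically zero for $x\ne0$.

Each $L_\sigma$ has rank at most $4$, since $-1\notin\mathrm{SO}(V)$. Let
$\mathcal N$ be the set of $k$-points $t$ of the disc such that $h_x(t)=0$ for some
$\sigma\in G_k$ and some $x\in\mathbb P(L_\sigma\otimes\BQ_2)$. We claim that
$\mathcal N$ has measure zero. Put $\nu=[k:\BQ_2]$, and normalize $x$ by making one
of its coordinates equal to $1$. If $h_x(t)=0$, then some partial derivative of
$h_x$, possibly of order zero, vanishes at $t$ and has non-zero differential there.
The same holds for one of its coordinates in a fixed basis of $k'/k$. So the pairs
$(x,t)$ with $h_x(t)=0$ lie in countably many $\BQ_2$-analytic submanifolds of
codimension $\nu$. These have dimension at most $3+5\nu-\nu<5\nu$, so their
projections to the disc have measure zero.

Let $t\notin\mathcal N$ be a $k$-point. By compactness, $|h_x(t)|$ is bounded below
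as $x$ runs over the primitive vectors of the $L_\sigma\otimes\BZ_2$. Hence none of
these $h_x$ vanishes at a $\ov k$-point of a small disc around $t$. By Step 3, no
$\Psi_D$ has an inert factor on that disc. Step 2 now gives an admissible ball
around $f_t$.
\end{proof}

\section{Regular chains and their density}

A $q$-chain $\Lambda$ is called \emph{regular} if it has rank $2$ and
$$
\mu(x)=1+\ord_q\lambda(x)
$$
for a linear form $\lambda:\Lambda\otimes\BZ_q\to\BZ_q$ whose kernel is spanned by
a vector $z$ with $Q(z)\ne0$.

\subsection{Independence modulo $2$}

\begin{prop}\label{parity}
Let $\Lambda$ be a separated regular $q$-chain which represents
$D_0\equiv5\bmod8$. Let $N$ be a multiple of $8$ prime to $q$. For $1\le i\le s$,
let $\Lambda_i$ be a separated $p_i$-chain with $p_i\ne q$. Then there is
$D\equiv D_0\bmod N$ such that
$$
m_\Lambda(D)+\sum_{i=1}^sm_{\Lambda_i}(D)\equiv1\bmod2 .
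$$
\end{prop}

\begin{proof}
Identify $\Lambda\otimes\BQ$ with an imaginary quadratic field $E$, so that $Q$ is a
multiple of the norm. Call $\Lambda_i$ \emph{similar} if it has rank $2$ and its
field is also $E$. In that case embed it in $E$ in the same way. Choose an integer
$c\ge1$ such that $\BZ+c\CO_E$ preserves $\Lambda$ and all similar $\Lambda_i$.

For the other $\Lambda_i$ choose distinct large primes $r_i$ that split in $E$. If
$\Lambda_i$ has rank $2$, we also require $r_i$ to be inert in its field. Then
$\Lambda_i$ represents no integer exactly divisible by $r_i$, while
$\Lambda\otimes\BZ_{r_i}$ is a hyperbolic plane. Since $Q(z)\ne0$, the vector $z$ is
invertible in $E\otimes\BQ_q$. By the Chinese remainder theorem there is
$\xi\in\Lambda$, of norm $D':=Q(\xi)$, such that
$$
D'\equiv D_0\bmod N,\qquad\ord_{r_i}D'=1,\qquad
\alpha_0:=z/\xi\in1+qc\,\CO_E\otimes\BZ_q .
$$

We take $D=D'\ell$, where $\ell=\alpha\ov\alpha$ is a large prime and
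$\alpha\in1+cN\CO_E$. Then $D\equiv D_0\bmod N$, and the chains that are not similar
do not represent $D$.

In $\Lambda$, and in each similar $\Lambda_i$, the vectors of norm $D$ are the
$\alpha\eta$ and $\ov\alpha\eta$ with $\eta$ of norm $D'$, and these are all
distinct. Indeed, at $\ell$ the lattice is free over $\CO_E\otimes\BZ_\ell$ on a
vector of unit norm. So a vector of norm $D$ is divisible there by exactly one of
$\alpha$ and $\ov\alpha$. At all other primes both are units of $\BZ+c\CO_E$.

Let $\alpha$ be sufficiently close to $1$ at each $p_i$. As $\Lambda_i$ is
separated, we get $\mu(\alpha\eta)=\mu(\eta)=\mu(\ov\alpha\eta)$ for its finitely
many vectors $\eta$ of norm $D'$. So every $m_{\Lambda_i}(D)$ is even.

It remains to arrange that
\begin{equation}\label{q-term}
m_\Lambda(D)\equiv\sum_{\pm\eta\in\Lambda,\ Q(\eta)=D'}
\big(\ord_q\lambda(\alpha\eta)+\ord_q\lambda(\ov\alpha\eta)\big)\bmod2
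\end{equation}
is odd. We claim that at $\alpha=\alpha_0$ the only infinite term is
$\ord_q\lambda(\alpha\xi)$. If $\lambda(\alpha_0\eta)=0$, then
$\eta/\xi\in\BQ_q\cap E=\BQ$, so $\eta=\pm\xi$. If $\lambda(\ov\alpha_0\eta)=0$,
then $\ov z\eta/\ov\xi=az$ with $a\in\BQ_q$, and taking norms gives $a=\pm1$. So
$z/\ov z$ is an element of $E$ of norm one. By Hilbert 90 it equals
$\gamma/\ov\gamma$ for some non-zero $\gamma\in\Lambda$. Then $z/\gamma\in\BQ_q$ and
$\lambda(\gamma)=0$, which is impossible as $\Lambda$ is separated.

All the other terms are therefore constant for $\alpha\in E\otimes\BQ_q$ near
$\alpha_0$. The term $\ord_q\lambda(\alpha\xi)$ takes every sufficiently large value
there. So the right side of \eqref{q-term} is odd on a non-empty open subset of
$1+qc\,\CO_E\otimes\BZ_q$. All our conditions on $\alpha$ now hold on some invertible
residue class of $\CO_E$. By Dirichlet's theorem for ray classes, this class
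contains infinitely many elements of prime norm.
\end{proof}

\subsection{Counting quintics modulo $q^2$}

\begin{prop}\label{count}
Let $D_0\equiv5\bmod8$ be positive and square-free, and let $r$ be a prime factor of
$D_0$. There is $c_0>0$ such that the following holds for all large primes $q$ with
$\left(\frac{-2q}r\right)=-1$. For a proportion at least $c_0/q$ of the monic
quintics modulo $q^2$, every lift $f\in\BZ_q[x]$ has $q$ as a quartic prime, and
$\Lambda_q(f)$ is regular and represents $D_0$.
\end{prop}

\begin{proof}
\emph{Step 1: quintics modulo $q$.}
Let $Z\subset Y$ be the image of $Z_{D_0}$. By Fact \ref{F:special}(v), the complex
surfaces with level $2$ structure and a solution of \eqref{theta} of label $\omega$
form an irreducible surface in the moduli space. The map from $Y_\BC$ onto the open
locus of Jacobians with level $2$ structure is a principal bundle under the affine
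group. So $Z_\BQ$ is a geometrically irreducible hypersurface, and the same holds
modulo large $q$. The points with more than one such solution lie in a subvariety
of dimension at most $3$. This follows from Fact \ref{F:special}(ii) over $\BQ$, and
hence holds modulo large $q$.

Let $\tau\in H$ be a $4$-cycle, and apply the Lang--Weil estimate to the twist of $Z$
by $\tau$. We get $q^4+O(q^{7/2})$ points of $Z(\ov\BF_q)$ whose coordinates are
permuted by Frobenius through $\tau$, and at which the solution $\theta$ of label
$\omega$ is unique. Frobenius sends $\theta$ to a solution of label $\omega+1$,
which must be $1-\theta$. So there are $\gg q^4$ quintics over $\BF_q$ with an
irreducible quartic factor whose lattice $\Lambda$ contains a vector $x$ of norm
$D_0$. Fix one of them, with Jacobian $\ov J$ and Frobenius endomorphism $\pi$.

\emph{Step 2: $\ov J$ is ordinary and $\Lambda$ has rank $2$.}
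As $\pi$ anticommutes with $\wt x$, its characteristic polynomial is $T^4+bT^2+q^2$
with $|b|\le2q$. The integer $b$ is even, because $\pi$ is unipotent on $\ov J[2]$.
If $\ov J$ is not ordinary, then $b\in\{0,\pm2q\}$. If $b=\pm2q$, then $\pi^2=\mp q$
is trivial on $\ov J[2]$, which is false.

If $b=0$, then $(\pi-q/\pi)^2=-2q$. The kernel of $\wt x$ on $\ov J[r]$ has dimension
$2$. The quotient by this kernel carries the non-degenerate alternating form
$e_r(\wt xu,w)$, where $e_r$ is the Weil pairing. Frobenius multiplies this form by
$-q$, so it has determinant $-q$ on the quotient. By Cayley--Hamilton, $\pi-q/\pi$
acts there as a scalar. Then $-2q$ is a square modulo $r$, contrary to assumption.
So $\ov J$ is ordinary.

The element $\pi-\pi^\dagger$ is antisymmetric and non-zero. Hence
$(\pi-\pi^\dagger)\wt x$ is symmetric, anticommutes with $\pi$, and is not a rational
multiple of $\wt x$. So $\Lambda$ has rank $2$.

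\emph{Step 3: lifts.}
Let $W=W(\ov\BF_q)$, and let $u,w$ be a basis of the \'etale Tate module
$\mathcal T=T_q(\ov J)$. A lift $f\in\BZ_q[x]$ has a Serre--Tate pairing
$\rho_f:\Sym^2\mathcal T\to1+qW$. For $y\in\Lambda$ represented by $\theta$, put
$$
n_y:=\theta u\cdot w-u\cdot\theta w\in\Sym^2\mathcal T,\qquad
\lambda_f(y):=q^{-1}\log\rho_f(n_y)\in W .
$$
By Fact \ref{F:ST} we have $\mu(y)=1+\ord_q\lambda_f(y)$. Since $\varphi y=-y$,
equivariance gives
$$
\varphi(\lambda_f(y))=-\det(\varphi|\mathcal T)\,\lambda_f(y).
$$
The solutions of this equation in $W$ form a line $\epsilon\BZ_q$, with
$\epsilon\in W^\times$ independent of the lift. So $\lambda_f/\epsilon$ is a
$\BZ_q$-valued linear form on $\Lambda$.

Suppose that $n_y\equiv0\bmod q$. Then $\theta$ acts on $\mathcal T/q\mathcal T$ as an
integer $a$. So $\theta-a$ kills the \'etale part of $\ov J[q]$. Being symmetric, it
also kills the multiplicative part. Hence $y\in qL(\ov J)\cap\Lambda=q\Lambda$. Thus
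$n_{y_1}$ and $n_{y_2}$ are independent modulo $q$ for a basis $y_1,y_2$ of
$\Lambda$. Since the family of quintics is versal, the affine map
$$
\BF_q^5\longrightarrow\mathrm{Hom}(\Lambda,\BF_q),\qquad
g\longmapsto\lambda_{f+qg}/\epsilon\bmod q
$$
is surjective. Here $g$ runs over the polynomials of degree at most $4$.

The form $Q$ is non-zero on $\Lambda/q\Lambda$, as it represents $D_0$. So it has at
most two isotropic lines. At least $(q-1)^2$ of the $q^2$ linear forms therefore have
an anisotropic line as kernel. For the corresponding classes modulo $q^2$ the chain
is regular.
\end{proof}

\section{Comparison of two curves}

The main theorems follow from a statement about pairs of curves.

\begin{thm}\label{compare}
Let $S$ be a finite set of primes of $K$ containing those above $2$. Let
$f,f'\in\CO_K[x]$ be generic, each with at least four distinct roots modulo every
prime outside $S$. Let $D_0\equiv5\bmod8$ and $8\mid N$. Let $q\nmid N$ be a rational
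prime below no prime of $S$, and let $\fq\mid q$. Assume the following.
\begin{itemize}
\item[(a)] $s_v(f,D)=s_v(f',D)$ for all $v\in S$ and all $D\equiv D_0\bmod N$.
\item[(b)] $\fq$ is a quartic prime of $f$, and $\Lambda_\fq(f)$ is regular and
represents $D_0$.
\item[(c)] $f$ has no other quartic prime above $q$, and $f'$ has none.
\end{itemize}
Then $C_f$ or $C_{f'}$ has infinitely many trace zero primes.
\end{thm}

\begin{proof}
Add the relations \eqref{reciprocity} for $f$ and $f'$. By (a), Lemma \ref{no cycle}
and Proposition \ref{good}, for all $D\equiv D_0\bmod N$ we get
$$
\sum_vm_{\Lambda_v(f)}(D)+\sum_vm_{\Lambda_v(f')}(D)\equiv0\bmod2 .
$$
Each sum runs over the quartic primes outside $S$ with non-zero lattice, and these
are trace zero primes. Suppose that there are finitely many. By (b) and (c), exactly
one of the chains comes from a prime above $q$, and it is regular and represents
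$D_0$. This contradicts Proposition \ref{parity}.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\fE$ be the set of $f\in\fX$ with only finitely many trace zero primes, and
suppose that it has positive upper density. We shrink $\fE$ twice, keeping its upper
density positive.

First, by Fact \ref{F:density} we may assume that all $f\in\fE$ are generic and have
at least four distinct roots modulo every prime outside a fixed finite set $S$. We
include the primes above $2$ in $S$.

Next let $v\in S$. By Proposition \ref{bad}, almost every point of $\CO_v^5$ lies in
a ball which is admissible or disjoint from $\fX$. Finitely many of these balls cover
all but a set of arbitrarily small measure, and that set is a finite union of residue
classes. So we may assume that $\fE$ lies in a single admissible ball for each
$v\in S$. Let $\rho>0$ be the upper density of the resulting set.

Let $Q_1,\dots,Q_s$ be the forms attached to these balls. They are definite of rank at
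most $2$. So there are distinct odd primes $r_1,\dots,r_s$ such that $Q_j$ represents
no integer exactly divisible by $r_j$. Choose a further prime $r_0$, unramified in
$K$, such that
$$
D_0:=r_0r_1\cdots r_s\equiv5\bmod8 ,
$$
and put $N=8D_0^2$. Then condition (a) of Theorem \ref{compare} holds for all
$f,f'\in\fE$.

Let $\mathcal P$ be the set of sufficiently large primes $q$ that split completely in
$K$ and satisfy $\left(\frac{-2q}{r_0}\right)=-1$. It has positive density, since
$r_0$ is unramified in $K$. For $q\in\mathcal P$ choose $\fq\mid q$, and define two
sets of quintics.
\begin{itemize}
\item $A_q$ consists of those which lie modulo $\fq^2$ in one of the classes of
Proposition \ref{count}, and which split into distinct linear factors modulo the
other primes above $q$.
\item $B_q$ consists of those which split into distinct linear factors modulo every
prime above $q$.
\end{itemize}
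These sets are defined modulo $q^2$. Their densities satisfy $a_q\gg1/q$ and
$b_q\gg1$.

By the Chinese remainder theorem, $\prod(1-a_q)\ge\rho$ when $q$ runs over the primes
with $\fE\cap A_q=\emptyset$. So $\sum1/q$ converges over these primes. In the same
way, $\fE\cap B_q=\emptyset$ for only finitely many $q$. Since
$\sum_{q\in\mathcal P}1/q$ diverges, there is a $q$ for which we can choose
$f\in\fE\cap A_q$ and $f'\in\fE\cap B_q$. This pair contradicts Theorem
\ref{compare}.
\end{proof}

\begin{proof}[Proof of Theorems A and C]
Theorem C is a special case of Theorem B. For Theorem A, the substitution
$(x,y)\mapsto(4x,16(2y+x))$ identifies $y^2+xy=g(x)$ with $C_f$, where
$$
f(x)=2^{10}g(x/4)+16x^2 .
$$
The map $g\mapsto f$ is an affine injection of $\CO_K^5$ into itself. So the preimage
of a set of density zero has density zero. In particular $f$ is generic for almost
all $g$, by Fact \ref{F:density}(i).

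It remains to show that $f\in\fX$. Modulo a prime above $2$, the curve $y^2+xy=g(x)$
is integral of arithmetic genus two, and it is smooth away from the point with $x=0$.
If that point is singular, the term $xy$ makes it a node, and $J_f$ has semistable
reduction of toric rank one. Otherwise the curve is a smooth separable double cover of
$\mathbb P^1$, branched exactly at $0$ and $\infty$. It then has $2$-rank one by the
Deuring--Shafarevich formula. In neither case is $J_f$ potentially supersingular.
\end{proof}

\begin{remark}\label{limits}
In Elkies' proof the non-zero local term comes from a real place. Here all
archimedean terms vanish, and a regular chain supplies the non-zero term. This is why
$K$ may be totally imaginary.

The Weierstrass point enters through Lemma \ref{labels}, which bounds the ranks of our
lattices by $2$. For a general sextic, a good prime with $\pi^2=p$ gives a lattice of
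rank $4$. At a potentially supersingular dyadic prime the bound on the rank is also
lost. We have no analogue of Proposition \ref{parity} for lattices of rank $3$ or $4$,
and these cases remain open.
\end{remark}

\appendix

\section{Standard results}

\begin{fact}\label{F:special}
{\rm(i)} Over $\BZ[1/2]$ the family $J_f$ is versal: the map from the space of
separable monic quintics to the moduli stack of principally polarized abelian
surfaces is smooth.

{\rm(ii)} In characteristic zero, the locus where $\rank L(A)\ge n$ is a countable
union of subvarieties of codimension at least $n$.

{\rm(iii)} For a principally polarized abelian scheme of relative dimension $2$, the
solutions of \eqref{theta} form a finite unramified scheme over the base. When $2$ is
invertible, the locus in a formal deformation over which a given symmetric
endomorphism lifts is defined by one equation.

{\rm(iv)} For an abelian scheme over an Artinian local ring of residue characteristic
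$p$, every endomorphism of the closed fibre lifts after multiplication by a fixed
power of $p$.

{\rm(v)} Let $D$ be square-free, and let $\CO$ be the ring of integers of
$\BQ(\sqrt D)$, with different $\mathfrak d$. The complex pairs $(A,\theta)$
satisfying \eqref{theta} are parametrized by
$\SL(\CO\oplus\mathfrak d^{-1})\backslash\mathbb H^2$. This group maps onto
$\SL_2(\CO/2\CO)=\SL_2(\BF_4)$.
\end{fact}

For (i), the Torelli map is \'etale in genus two. In a deformation of $C_f$ the
Weierstrass point at infinity deforms, so the deformation is again given by a monic
quintic. For (ii) and (v) see \cite[Chapter IX]{vdG} and \cite{KR}. For (iii) see
\cite{KR} and \cite[Theorem 2.3.3]{Oort}. Part (iv) is \cite[Lemma 1.1.3]{Katz}.

\begin{fact}[Serre--Tate; {\cite[Theorem 2.1]{Katz}}]\label{F:ST}
Let $A/\ov\BF_q$ be ordinary and principally polarized, with \'etale Tate module
$\mathcal T$. Its polarized formal deformation space is
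$\mathrm{Hom}(\Sym^2\mathcal T,\widehat{\mathbb G}_m)$, compatibly with
automorphisms of the ground field. A symmetric $\theta$ lifts to the deformation
$\rho$ if and only if $\rho(\theta u\cdot w)=\rho(u\cdot\theta w)$ for all
$u,w\in\mathcal T$.
\end{fact}

\begin{fact}\label{F:semi}
{\rm(i) (\cite[I.2.7]{FC})} Over a Noetherian normal domain, a homomorphism between
the generic fibres of semi-abelian schemes extends uniquely.

{\rm(ii) (\cite[\S\S10--12]{SGA})} For the Jacobian of a stable curve over a local
field, symmetric endomorphisms are self-adjoint for the monodromy pairing on the
character group. This is the positive definite pairing on $H_1$ of the dual graph in
which each edge has length equal to the thickness of its node.
\end{fact}

\begin{fact}[\cite{BO}; see also \cite{MP}]\label{F:cris}
Let $k'$ be a $p$-adic field, and let $\CJ$ be an abelian scheme over a power series
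ring over $\CO_{k'}$, with closed fibre $A$. On the open unit polydisc, the
Gauss--Manin connection identifies $H^1_{\mathrm{dR}}(\CJ)$ with the constant bundle
with fibre $H^1_{\mathrm{cris}}(A)\otimes k'$. An endomorphism of a fibre acts through
its reduction, and $\End(A)\otimes\BQ_p$ acts faithfully.
\end{fact}

\begin{fact}\label{F:density}
{\rm(i)} The generic quintics have density one.

{\rm(ii)} The set of $f$ having at most three distinct roots modulo some prime of norm
greater than $X$ has upper density tending to $0$ as $X\to\infty$.
\end{fact}

For (i), the Galois group is $S_5$ for almost all $f$ \cite{Coh}, and this implies that
$f$ is generic \cite{Zar}. The quintics with at most three distinct roots form a closed
subset of codimension two. So (ii) is Ekedahl's sieve \cite{Eke}, applied to the union
of the conjugates of this subset in $\mathrm{Res}_{K/\BQ}\mathbb A^5$.

\end{document}
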